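# Escape of mass for cusp forms in higher rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study high energy limits of Maass cusp forms on locally symmetric spaces of real rank at least two and rational rank one. For a class of such spaces containing all noncompact irreducible finite volume quotients of products of rank one symmetric spaces, we show that a definite proportion of the mass does not escape to infinity. On Hilbert modular varieties every limit dominates a fixed multiple of the volume. The spectral parameters are assumed to stay away from the walls, and no Hecke operators are used.

The proof applies a one-dimensional uncertainty principle along the fastest expanding directions, following Dyatlov–Jézéquel and Athreya–Dyatlov–Miller, and combines it with the geometry of cusp excursions of flats.

## 1. Introduction

Let $\mathcal M=\Gamma\backslash G/K$ be a noncompact locally symmetric space of finite volume, normalized to have volume one. Let $u_j$ be $L^2$ normalized Maass cusp forms whose eigenvalues tend to infinity. Along a subsequence, the measures $|u_j|^2\,d\mathrm{vol}$ converge vaguely to a measure $\bar\mu$ of mass at most one. Quantum unique ergodicity predicts that $\bar\mu=\mathrm{vol}$, but it is not clear even that $\bar\mu\ne0$.

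**Question.** Can a sequence of cusp forms lose all of its mass into the cusps?

For Hecke eigenforms, escape of mass was ruled out by Soundararajan [So] on the modular surface, by Zaman [Za] on Hilbert modular varieties, and by de Faveri–Shem-Tov [dFS] on a hyperbolic 4-manifold. See [Li, SS] for the resulting equidistribution theorems. These arguments rest on Hecke relations.

Without Hecke operators, Anantharaman–Silberman [AS] found a Haar component in the quantum limits of certain compact higher rank quotients. They point out that escape of mass prevents them from treating noncompact ones. In rank one, a preprint of Cohen–Li–Tao on escape of mass for hyperbolic surfaces is announced in [CD]; we have not seen it.

There are two obstacles to answering the Question by semiclassical methods:

1. The entropy bounds of [AN, AS] give at most half of the maximal entropy. This is exactly the value at which the inequalities between entropy and escape of mass [ELMV, Ka] become empty.
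2. Wave packets of Eisenstein series are very accurate quasimodes and do escape completely, so cuspidality has to enter.

We use an idea of Dyatlov–Jézéquel [DJ] and Athreya–Dyatlov–Miller [ADM]. If one propagates just until the fastest direction reaches the Planck scale, the slower directions are frozen, and a one-dimensional uncertainty principle applies. Here it says that an orbit cannot descend from a cusp at one time and climb into a cusp one Ehrenfest time later.

In rank one this is compatible with total escape, provided the excursions are synchronized with the Ehrenfest time. In higher rank we can add any sufficiently slow flow without changing the fast directions. Total escape would then make the property of climbing invariant under the slow flow, and the shape of the excursions rules this out.

### 1.1. Setting and the first result

Let $\mathbf G$ be a connected almost $\mathbb Q$-simple algebraic group of $\mathbb Q$-rank one. Assume that $G=\mathbf G(\mathbb R)^\circ$ has real rank at least two, and let $\Gamma\subset G$ be an arithmetic subgroup. Let $\mathfrak a$ be a maximal split Cartan subspace of $\mathfrak g$, with restricted roots $\Delta$. We assume one of the following.

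**(A)** $\mathfrak g$ is not simple, and one of its simple ideals has restricted root system different from $G_2,F_4,E_8$.

**(B)** $\mathfrak g$ is simple, and no root of maximal length in $\Delta$ is a root of the Levi factor of a proper $\mathbb Q$-parabolic subgroup.

By Margulis's arithmeticity theorem, (A) covers all nonuniform irreducible lattices in products of at least two rank one groups. Examples of (B) are the nonuniform unitary lattices in $\mathrm{SL}_3(\mathbb R)$ and the $\mathbb Q$-rank one lattices in $\mathrm{Sp}_4(\mathbb R)$.

A cusp form is a joint eigenfunction in $L^2(\mathcal M)$ of the invariant differential operators, all of whose constant terms vanish. As in [SV, AS], we call a sequence of normalized cusp forms *nondegenerate* if the spectral parameters are $i\lambda_j$, where
$$
\lambda_j\in\mathfrak a^*,\qquad |\lambda_j|\to\infty,\qquad \lambda_j/|\lambda_j|\to\lambda_\infty,\qquad \langle\lambda_\infty,\alpha\rangle\neq0\ \text{ for all }\alpha\in\Delta .
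$$

**Theorem 1.** *Assume (A) or (B). There is $c>0$, depending only on $\mathbf G$, such that every vague limit $\bar\mu$ of a nondegenerate sequence of cusp forms on $\mathcal M$ satisfies $\bar\mu(\mathcal M)\ge c$.*

To our knowledge this is the first such bound in higher rank without Hecke operators. For most of these spaces we know of no earlier bound even for Hecke eigenforms.

### 1.2. Hilbert modular varieties

**Theorem 2.** *Let $F$ be a number field with at least two archimedean places, one of them real, and let $\Gamma$ have finite index in $\mathrm{SL}_2(\mathcal O_F)$. Then every vague limit of a nondegenerate sequence of cusp forms satisfies*
$$
\bar\mu\ \ge\ \tfrac12\,\bar\mu(\mathcal M)\,\mathrm{vol}\ \ge\ \tfrac c2\,\mathrm{vol}.
$$

In particular, $\liminf\int_\Omega|u_j|^2\ge\frac c2\mathrm{vol}(\Omega)$ for every open set $\Omega\subset\mathcal M$ and every nondegenerate sequence.

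**Remark.** We do not prove that no mass escapes. We also do not treat lattices of higher rational rank such as $\mathrm{SL}_3(\mathbb Z)$, rational rank one lattices outside (A) and (B), or parameters approaching a wall.

### 1.3. Structure of the paper

- §2 describes the cusps and the fast directions.
- §3 shows that climbing into a cusp is not preserved by the slow flow.
- §4 reduces both theorems to the key estimate, Proposition 4.5.
- §5 proves the key estimate.

## 2. Cusps and fast directions

### 2.1. Notation

Put $X=\Gamma\backslash G$, with its invariant probability measure $dx$. The group $G$ acts on functions by $R(g)w(x)=w(xg)$, and $\mathfrak g$ acts by the corresponding vector fields. Let $\mathcal D\subset L^2(X)$ be the space of functions all of whose derivatives lie in $L^2$. The norms $\|a\|_{C^N}$ are suprema of derivatives along these vector fields.

Let $\theta$ be the Cartan involution, $A=\exp\mathfrak a$, $M$ the centralizer of $A$ in $K$, and $W$ the Weyl group. Write
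$$
\mathfrak g=\mathfrak m\oplus\mathfrak a\oplus\mathfrak q,\qquad \mathfrak q=\bigoplus_{\alpha\in\Delta}\mathfrak g_\alpha=\mathfrak n\oplus\bar{\mathfrak n},\qquad d=\dim\bar{\mathfrak n}.
$$
Elements of $\mathfrak a^*$ are extended by zero on $\mathfrak m\oplus\mathfrak q$. Norms on $\mathfrak g$ and its exterior powers come from the Killing form and $\theta$.

### 2.2. The height function

We use standard reduction theory [Bo]. Fix a $\Gamma$-invariant lattice $\mathfrak g_{\mathbb Z}\subset\mathfrak g_{\mathbb Q}$. All proper $\mathbb Q$-parabolic subgroups $P$ are conjugate. Let $q$ be the dimension of the nilradical $\mathfrak n_P$, and let $v_P$ generate $\bigwedge^q(\mathfrak n_P\cap\mathfrak g_{\mathbb Z})$.

Two distinct such subgroups are opposite, so the Killing pairing of their vectors is a nonzero rational number with bounded denominator. Hence there is $\epsilon_0>0$ such that, for each $g$, at most one $P$ satisfies $|g^{-1}v_P|\le\epsilon_0$. Define the *height*
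$$
\ell(\Gamma g)=\max\Big(0,\ \max_P\log\frac{\epsilon_0}{|g^{-1}v_P|}\Big).
$$
This is a proper continuous function on $X$.

If $\ell(x)>0$, let $v=g^{-1}v_P$ be the short vector and $p(x)$ the line through it. These lines belong to a compact $G$-orbit in projective space, a flag manifold, which we denote by $\partial X$. Decomposing $v=\sum v_\gamma$ into weight vectors for $\mathfrak a$, we have
$$
\ell(xe^H)=\log\epsilon_0-\tfrac12\log\sum_\gamma e^{-2\gamma(H)}|v_\gamma|^2,\qquad H\in\mathfrak a, \tag{2.1}
$$
whenever the right side is nonnegative. The right side is concave in $H$.

On $\{\ell>0\}$ every derivative of $\ell$ of positive order is a smooth function of $p(x)$, hence bounded. In particular
$$
H\ell=\sigma_H\circ p,\qquad \sigma_H([v])=\langle Hv,v\rangle/|v|^2 .
$$

Cuspidality is used only through the following inequality. If $w\in\mathcal D$ has vanishing constant terms, then
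$$
\int_{\ell>y}|w|^2\,dx\le Ce^{-y/q}\|\nabla w\|^2,\qquad y\ge1. \tag{2.2}
$$
Indeed, the region $\{\ell>y\}$ is fibered by compact orbits of unipotent radicals, and $w$ has mean zero on each fiber. For $g$ in a Siegel set, $\mathrm{Ad}(g^{-1})$ has norm $O(e^{-\ell/(2q)})$ on $\mathfrak n_P$. So (2.2) follows from the Poincaré inequality on finitely many fixed nilmanifolds.

Put $\bar X=X\sqcup\partial X$, where $x_n\to p\in\partial X$ means that $\ell(x_n)\to\infty$ and $p(x_n)\to p$. This is a compact metrizable space with a continuous right action of $G$, given on the boundary by $p\cdot g=g^{-1}p$.

By the Bruhat decomposition, the $A$-fixed points of $\partial X$ form one $W$-orbit. We write them as $p_\eta$, $\eta\in\Theta$, where $\eta\in\mathfrak a^*$ is the weight of the line. They have the following properties.

- The roots of the stabilizer of $p_\eta$ are those with $\langle\alpha,\eta\rangle\ge0$, and $\sigma_H(p_\eta)=\eta(H)$.
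- Each $\eta$ is nonzero on every simple ideal, because $\mathbf G$ is almost $\mathbb Q$-simple.
- If $H\in\mathfrak a$ is dual to $\eta$, then $\sigma_H$ attains its maximum only at $p_\eta$. Indeed, $p_\eta$ is the exterior product of all positive eigenspaces of $\operatorname{ad}H$.

**Lemma 2.1.** *A finite $A$-invariant measure on $\partial X$ is carried by the points $p_\eta$.*

*Proof.* By (2.1), $H\sigma_H\le0$, with equality only at eigenlines of $H$. Its integral vanishes by invariance. Take $H$ generic. ∎

### 2.3. Fast directions

Let
$$
\mathcal P=\{H\in\mathfrak a:\ |\alpha(H)|\le1\text{ for all }\alpha\in\Delta\}.
$$
A root $\alpha$ is *fast* for $H\in\mathcal P$ if $\alpha(H)=1$. The fast unstable space of $H$ is
$$
\mathfrak u_H=\bigoplus_{\alpha\ \mathrm{fast}}\mathfrak g_{-\alpha}.
$$
It is abelian, since a sum of two fast roots is not a root. The fast stable space is $\mathfrak u_{-H}$.

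Let $\alpha$ be fast for $H$. A Borel set $B\subset\bar X$ is *$(H,\alpha)$-thin* if, whenever $x$ and $x\exp Y$ lie in $B$ with $Y\in\mathfrak u_H$, the $\mathfrak g_{-\alpha}$-component of $Y$ is zero. From the description of the stabilizers,
$$
\{p_\eta\}\text{ is }(H,\alpha)\text{-thin if }\langle\alpha,\eta\rangle>0,\quad\text{and }(-H,-\alpha)\text{-thin if }\langle\alpha,\eta\rangle<0. \tag{2.3}
$$

The next lemma is the only place where (A) or (B) is used.

**Lemma 2.2.** *For each $\eta_0\in\Theta$ there are $H_1,H_2\in\mathfrak a$ such that:*

1. *for $|\tau|\le1$, the element $H_1+\tau H_2$ lies in $\mathcal P$ and has the same fast roots as $H_1$;*
2. *$\eta_0(H_1)>0$ and $\eta_0(H_2)\ne0$;*
3. *if $\eta,\eta'\in\Theta$ and $\eta(H_1)>0\ge\eta'(H_1)$, then some fast root $\alpha$ satisfies $\langle\alpha,\eta\rangle>0>\langle\alpha,\eta'\rangle$.*

*Proof.* 1. Assume (B). No root of maximal length is orthogonal to an element of $\Theta$. Since the rank is at least two, we can choose such a root $\alpha$ with $\langle\alpha,\eta_0\rangle>0$ and not proportional to $\eta_0$. Put $H_1=\alpha^\vee/2$. Its only fast root is $\alpha$, and (3) follows. Take a small $H_2\in\ker\alpha$ with $\eta_0(H_2)\neq0$.

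2\. Assume (A), and let $\mathfrak g_1$ be the simple ideal in question. There is a nonzero $H_1\in\mathfrak a\cap\mathfrak g_1\cap\mathcal P$ such that every root with $\alpha(H_1)>0$ has a positive multiple which is a fast root. In the reduced case take a minuscule coweight. For $BC_n$ take $H_1=\frac12(1,\dots,1)$.

The elements $\pm wH_1$, $w\in W$, have the same property and span $\mathfrak a\cap\mathfrak g_1$. So we may assume that $\eta_0(H_1)>0$. Take a small $H_2$ in another simple ideal with $\eta_0(H_2)\ne0$.

Call a root *separating* if $\langle\alpha,\eta\rangle>0>\langle\alpha,\eta'\rangle$. For (3) it suffices to show that $\eta-\eta'$ is a nonnegative combination of separating roots, since one of these is then positive on $H_1$.

For generic $\zeta$ and small $\epsilon>0$, consider the chambers containing $\eta+\epsilon\eta'+\epsilon^2\zeta$ and $\eta'+\epsilon\eta+\epsilon^2\zeta$. Their closures contain $\eta$ and $\eta'$ respectively, and the walls between them are exactly those of the separating roots. A minimal gallery from the first to the second crosses only these walls, each from its positive side. Every closed chamber contains one point of $\Theta$, and crossing the wall of $\alpha$ subtracts from that point a nonnegative multiple of $\alpha$. This proves the claim. ∎

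## 3. Heights along flats

Fix $\eta_0$ and $H_1,H_2$ as in Lemma 2.2. All constants in this section depend only on $\mathbf G$. Choose $\Lambda\ge1$ bounding $|\sigma_{H_1}|$ and $|\sigma_{H_2}|$. Choose $\kappa\in(0,1]$ such that
$$
\eta_0(H_1)\ge3\kappa,\qquad|\eta_0(H_2)|\ge3\kappa,\qquad \eta(H_1)\notin(0,\kappa)\ \text{ for all }\eta\in\Theta .
$$
Take smooth functions $\beta,\chi:\mathbb R\to[0,1]$ with $\beta=0$ on $(-\infty,\kappa/2]$, $\beta=1$ on $[\kappa,\infty)$, $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. For $L\ge1$, the function
$$
f_L=\beta(H_1\ell)\,\chi(\ell/L)
$$
detects points which climb into a cusp in the direction $H_1$. We call $x$ *good* if
$$
\ell(x)\ge4L,\qquad H_1\ell(x)\ge2\kappa,\qquad |H_2\ell(x)|\ge2\kappa .
$$
Put $f_x(s,t)=f_L(xe^{sH_1+tH_2})$. Near a good point, $f_x$ is far from every function of $s$ alone.

**Lemma 3.1.** *There is $c_1>0$ such that, if $x$ is good and $y=\ell(x)$, then for every measurable $g:\mathbb R\to\mathbb R$,*
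$$
\int_{|s|,|t|\le y/\kappa}\big(f_x(s,t)-g(s)\big)^2\,ds\,dt\ge c_1y^2 .
$$

*Proof.* Put $\Phi(s,t)=\ell(xe^{sH_1+tH_2})$, $r=y/(4\Lambda)$ and $\delta=\kappa/(8\Lambda)$. The function $\Phi$ is nonnegative and $\Lambda$-Lipschitz in each variable.

1\. On the square $|s|,|t|\le r$ we have $\Phi\ge y/2\ge2L$, and $\Phi$ is concave there by (2.1). Concavity gives $\Phi(0,0)-\Phi(-\delta r,0)\ge2\kappa\delta r$. Hence, for $|t|\le\delta^2r$,
$$
\Phi(0,t)-\Phi(-\delta r,t)\ge(2\kappa-2\Lambda\delta)\,\delta r\ge\kappa\delta r .
$$
By concavity again, $\partial_s\Phi\ge\kappa$ for $-r\le s\le-\delta r$. Thus
$$
f_x=1\quad\text{on }[-r,-\delta r]\times[-\delta^2r,\delta^2r]. \tag{3.1}
$$

2\. Since $|\partial_t\Phi(0,0)|\ge2\kappa$, (2.1) and concavity give $t_1$ with $|t_1|\le y/(2\kappa)$ and $\Phi(0,t_1)=0$. Let $|t-t_1|\le\delta^2r$. As $\Phi\ge0$,
$$
\int_{-r}^0\partial_s\Phi(s,t)\,ds\le\Phi(0,t)\le\Lambda\delta^2r .
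$$
Let $m$ be the measure of the set of $s\in[-r,0]$ with $f_x(s,t)=0$. The integrand is at least $-\Lambda$ on this set and at least $\kappa/2$ elsewhere. Therefore
$$
\tfrac\kappa2(r-m)-\Lambda m\le\Lambda\delta^2r,
$$
which gives $m\ge2\delta r$.

3\. By (3.1), for each such $t$ there is a set of $s\in[-r,-\delta r]$, of measure at least $\delta r$, on which $f_x(s,t)=0$ and $f_x(s,t-t_1)=1$. For these $s$,
$$
\big(f_x(s,t)-g(s)\big)^2+\big(f_x(s,t-t_1)-g(s)\big)^2\ge\tfrac12 .
$$
Integrating in $s$ and $t$ bounds the integral in the lemma below by $\delta^3r^2/2$. ∎

Good points may have very different heights, so we combine the scales with a maximal inequality. Put $\varepsilon=\kappa/8$.

**Corollary 3.2.** *Let $T>0$, $I=[-T/4,T/4]$ and $x\in X$. The set of $(s,t)\in[-T/8,T/8]^2$ for which $xe^{sH_1+tH_2}$ is good and has height at most $\varepsilon T$ has measure at most*
$$
\frac CT\int_{I^3}\big(f_x(s,t)-f_x(s,t')\big)^2\,ds\,dt\,dt' .
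$$

*Proof.* Let $g(s)$ be the mean of $f_x(s,\cdot)$ over $I$. By Lemma 3.1, each point of the set is the center of a square contained in $I^2$ on which $(f_x-g)^2$ has mean at least $c_1\kappa^2/4$. The Hardy–Littlewood inequality bounds the measure of the set by $C\int_{I^2}(f_x-g)^2$. Finally,
$$
\int_{I^2}(f_x-g)^2=\frac1T\int_{I^3}\big(f_x(s,t)-f_x(s,t')\big)^2 .\qquad∎
$$

## 4. From the key estimate to Theorems 1 and 2

Fix a nondegenerate sequence $u_j$ with vague limit $\bar\mu$. Put
$$
h=|\lambda_j|^{-1},\qquad T=\tfrac12\log(1/h),\qquad \widetilde Y=Y-i\lambda_j(Y)\quad(Y\in\mathfrak g).
$$
Limits in $j$ are taken along a fixed nonprincipal ultrafilter. In particular, bounded sequences of operators have weak limits.

### 4.1. Wave packets

The following description of a representation near a point of its coadjoint orbit is in the spirit of [NV].

The form $\omega(Y,Y')=\lambda_\infty([Y,Y'])$ is symplectic on $\mathfrak q$, because $\lambda_\infty$ is regular. It pairs $\mathfrak g_\alpha$ with $\mathfrak g_{-\alpha}$. On $\mathcal H=L^2(\bar{\mathfrak n})$, with variable $t$ and Schwartz space $\mathcal S$, define linearly in $Y$
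$$
\widehat Y=-\partial_Y\ \ (Y\in\bar{\mathfrak n}),\qquad \widehat Y=i\omega(Y,t)\ \ (Y\in\mathfrak n),\qquad \widehat Y=0\ \ (Y\in\mathfrak m\oplus\mathfrak a).
$$
The unitary operators $e^{\widehat Y}$, $Y\in\mathfrak q$, generate the irreducible Schrödinger representation.

A *packet* is a uniformly bounded sequence $J=(J_j)$ of operators $\mathcal H\to L^2(X)$, mapping $\mathcal S$ into $\mathcal D$, with the following property. For all $Y_1,\dots,Y_k\in\mathfrak g$ there are a Schwartz seminorm $\|\cdot\|_*$ and numbers $\epsilon_j\to0$ such that
$$
\big\|h^{k/2}\widetilde Y_1\cdots\widetilde Y_kJ_j\varphi-J_j\widehat Y_1\cdots\widehat Y_k\varphi\big\|\le\epsilon_j\|\varphi\|_*,\qquad\varphi\in\mathcal S. \tag{4.1}
$$
Differentiating $R(e^{(1-s)h^{1/2}Y})J_je^{s\widehat Y}\varphi$ in $s$ and using density, we obtain
$$
R(e^{h^{1/2}Y})J_j\varphi-J_je^{\widehat Y}\varphi\to0\qquad(\varphi\in\mathcal H), \tag{4.2}
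$$
locally uniformly in $Y\in\mathfrak q$.

The form $u_j$ generates an irreducible cuspidal subrepresentation $\pi_j\subset L^2(X)$, isomorphic to the spherical unitary principal series with parameter $\lambda_j$. We realize it on $L^2(\bar N)$ as in [Kn, Chapter VII], with coordinates $\bar n=\exp Z$. Let $\iota_j:\mathcal H\to\pi_j$ be the isometry sending $\varphi$ to $h^{-d/4}\varphi(h^{-1/2}Z)$.

**Lemma 4.1.** *The sequence $\iota=(\iota_j)$ is a packet.*

*Proof.* In this realization $Y\in\mathfrak g$ acts by
$$
-V_Y+(i\lambda_j+\rho)\big(\mathrm{Ad}(e^{-Z})Y\big).
$$
Here $\rho$ is the half sum of the positive roots, and $V_Y$ is a polynomial vector field whose value at $0$ is the $\bar{\mathfrak n}$-component of $Y$. Also
$$
\mathrm{Ad}(e^{-Z})Y=Y+[Y,Z]+O(|Z|^2)
$$
is polynomial in $Z$. After the substitution $Z=h^{1/2}t$, the operator $h^{1/2}\widetilde Y$ becomes a differential operator whose coefficients are polynomials of bounded degree converging to those of $\widehat Y$. This gives (4.1) on $C_c^\infty$. Since the generators are closed, it extends to $\mathcal S$. ∎

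### 4.2. Long time propagation

We build the quantum flow from the center of the enveloping algebra. Central elements are used in a related way in [SV].

There are real invariant polynomials $P_1,\dots,P_r$ on $\mathfrak g^*$, $r=\dim\mathfrak a$, whose differentials at every $\lambda\in\mathfrak a^*$ near $\lambda_\infty$ form a basis of $\mathfrak a$. For products of rank one groups these are the Killing forms of the factors.

In general, extend $\mathfrak a$ to a Cartan subalgebra $\mathfrak h$ and let $H\in\mathfrak a$. The stabilizer of $\lambda_\infty$ in the complex Weyl group fixes $H$. Take a polynomial on $\mathfrak h_{\mathbb C}^*$ with differential $H$ at $\lambda_\infty$ and zero differential at the other points of the Weyl orbit. Average it, extend it by Chevalley's theorem, take the real part, and symmetrize under $-\theta$. The resulting invariant polynomial has differential proportional to $H$ at $\lambda_\infty$, with nonzero factor. Its differential at any regular $\lambda\in\mathfrak a^*$ lies in $\mathfrak m\oplus\mathfrak a$ and is fixed by $-\theta$, so it lies in $\mathfrak a$.

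For $H\in\mathfrak a$, let $P_{H,j}(\xi)$ be the linear combination of the polynomials $h^{-1}P_l(h\xi)$ whose differential at $\lambda_j$ is $H$. Quantize it by the symmetrization map $Y^k\mapsto(-iY)^k$, and subtract the scalar by which the result acts on $\pi_j$. We obtain a symmetric central element $Z_j(H)$, linear in $H$, which vanishes on $\pi_j$. Taylor expansion at $\lambda_j$ gives, for some fixed $N$ and bounded $H$,
$$
iZ_j(H)=\mathrm{const}+H+\sum_{k=2}^N\ \sum_{Y_1,\dots,Y_k}O(h^{k-1})\,\widetilde Y_1\cdots\widetilde Y_k. \tag{4.3}
$$
Here and below the $Y_l$ range over a fixed basis of weight vectors of $\mathfrak g$, whose weights $\gamma_l$ lie in $\Delta\cup\{0\}$.

Each $Z_j(H)$ acts by a real scalar on each irreducible unitary representation. The direct integral decomposition of $L^2(X)$ therefore defines a unitary representation of $\mathfrak a$,
$$
U_j(H)=e^{iTZ_j(H)}.
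$$
It commutes with $R(G)$, preserves $\mathcal D$, and is the identity on $\pi_j$.

**Lemma 4.2.** *Let $a$ be a smooth function on $X$, bounded with all its derivatives. For $w\in\mathcal D$ and $H$ in a bounded set,*
$$
\big\|[iZ_j(H),a]w-(Ha)w\big\|\le C\|a\|_{C^N}\Big(h\|w\|+\sum_{k=1}^N\sum h^k\|\widetilde Y_1\cdots\widetilde Y_kw\|\Big), \tag{4.4}
$$
*and $\big\|a(\cdot\,e^{TH})w-U_j(H)\,a\,U_j(-H)w\big\|$ is at most*
$$
C\|a\|_{C^N}\int_0^T\Big(h\|w\|+\sum_{k=1}^N\sum h^ke^{t(\gamma_1+\dots+\gamma_k)(H)}\|\widetilde Y_1\cdots\widetilde Y_kw\|\Big)dt. \tag{4.5}
$$

*Proof.* The first bound follows from (4.3) and the Leibniz rule. For the second, write $Z=Z_j(H)$ and $a_t=a(\cdot\,e^{tH})=R(e^{tH})\,a\,R(e^{-tH})$. Then
$$
\partial_t\big(e^{-itZ}a_te^{itZ}\big)=e^{-itZ}R(e^{tH})\big(Ha-[iZ,a]\big)R(e^{-tH})e^{itZ}.
$$
Apply this to $e^{-iTZ}w$ and use (4.4). The operators $\widetilde Y_l$ commute with $e^{itZ}$, and $\widetilde Y_lR(e^{-tH})=e^{t\gamma_l(H)}R(e^{-tH})\widetilde Y_l$. Integrating in $t$ gives (4.5). ∎

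Fix a unit vector $\varphi_0\in\mathcal S$, and put $w_j=\iota_j\varphi_0$ and $\mu_j=|w_j|^2dx$. Since $Z_j(H)w_j=0$, Lemma 4.2 and (4.1) give
$$
\Big|\int Ha\,d\mu_j\Big|\le Ch^{1/2}\|a\|_{C^N} \tag{4.6}
$$
and
$$
\big\|a(\cdot\,e^{TH})w_j-U_j(H)(aw_j)\big\|\le Ch^{1/4}\|a\|_{C^N}\qquad\text{for }H\in\tfrac12\mathcal P. \tag{4.7}
$$
Moreover $\|\nabla w_j\|^2=O(h^{-2})=O(e^{4T})$, so (2.2) gives
$$
\mu_j(\ell>5qT)\to0. \tag{4.8}
$$

### 4.3. The limiting Hilbert space

If $J,J'$ are packets, then by (4.2) the weak limit of $J_j'^*J_j$ commutes with every $e^{\widehat Y}$. It is therefore a scalar, which we denote by $\langle J,J'\rangle$. Let $\mathcal K$ be the Hilbert space obtained from packets by dividing by null vectors and completing. Let $\psi\in\mathcal K$ be the unit vector defined by $\iota$.

Let $\mathcal A\subset C(\bar X)$ be the dense subalgebra of smooth vectors for the action of $G$. By the Leibniz rule, multiplication by $a\in\mathcal A$ maps packets to packets. This extends to a $*$-representation of $C(\bar X)$ on $\mathcal K$, with a projection valued measure $E$.

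Every bounded sequence $H=(H_j)$ in $\mathfrak a$ defines a unitary operator on $\mathcal K$ by $U(H)J=(U_j(H_j)J_j)$. These operators satisfy
$$
U(H+H')=U(H)U(H'),\qquad U(H)\psi=\psi .
$$
Define the probability measure $\mu(B)=\|E(B)\psi\|^2$ on $\bar X$. It is the limit of the measures $\mu_j$.

**Lemma 4.3.** *The measure $\mu$ is $A$-invariant, and $\mu|_X$ projects to $\bar\mu$.*

*Proof.* Invariance follows from (4.6). For the second statement, let $a\in\mathcal A$ be $K$-invariant with $\mu(a)=0$. We must show that $\langle au_j,u_j\rangle\to0$.

1\. Let $\varphi\ge0$ be a nonzero radial test function with small support, and put $v=\iota_j\varphi$. This vector is $M$-invariant. In the realization on $\bar N$, the vector $u_j$ is a constant of fixed modulus times $e^{-(i\lambda_j+\rho)(\mathsf H(e^Z))}$. The Iwasawa projection $\mathsf H$ satisfies $\mathsf H(e^Z)=O(|Z|^2)$. Hence $|\langle v,u_j\rangle|^2\ge ch^{d/2}$.

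The average of $v$ over $K$ is $\langle v,u_j\rangle u_j$, so
$$
|\langle v,u_j\rangle|^2\langle au_j,u_j\rangle=\int_{K/M}\langle aR(k)v,v\rangle\,dk. \tag{4.9}
$$

2\. Put $\lambda^k=\lambda_j\circ\mathrm{Ad}(k^{-1})$. By regularity there is a unit vector $Y\in\mathfrak g$ with
$$
(\lambda^k-\lambda_j)(Y)\ge ch^{-1}\operatorname{dist}(kM,eM).
$$
By (4.1), each application of $Y-i\lambda^k(Y)$ to $R(k)v$, or of $\widetilde Y$ to $v$, costs $O(h^{-1/2})$. Repeated integration by parts along $Y$ therefore bounds the integrand in (4.9) by
$$
C_n\big(1+h^{-1/2}\operatorname{dist}(kM,eM)\big)^{-n}\qquad\text{for every }n .
$$
If $k=e^{h^{1/2}Y}$ with $Y$ in a bounded subset of $\mathfrak k\cap\mathfrak q$, then by (4.2) the integrand tends uniformly to $\mu(a)\langle e^{\widehat Y}\varphi,\varphi\rangle=0$. Since $\dim K/M=d$, the right side of (4.9) is $o(h^{d/2})$. ∎

In particular, the escaping mass is
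$$
m_\infty:=\mu(\partial X)=1-\bar\mu(\mathcal M).
$$
By Lemma 2.1 it is carried by the points $p_\eta$.

### 4.4. The slow flow

Choose $\eta_0\in\Theta$ with $\mu(\{p_{\eta_0}\})\ge m_\infty/|W|$, and take $H_1,H_2$ as in Lemma 2.2. Put
$$
V_+=\{p_\eta:\eta(H_1)>0\},\qquad V_-=\{p_\eta:\eta(H_1)\le0\},\qquad\psi_\pm=E(V_\pm)\psi .
$$

**Lemma 4.4.** *There is $c_2>0$, depending only on $\mathbf G$, such that*
$$
\sup_\tau\big\|(U(\tau H_2)-1)\psi_+\big\|^2\ge c_2m_\infty,
$$
*where $\tau=(\tau_j)$ ranges over sequences in $[-\frac12,\frac12]$.*

*Proof.* Constants in this proof depend only on $\mathbf G$, except in the error terms.

1\. We first show that enough mass lies at heights below $\varepsilon T$. Let $H_0$ be dual to $\eta_0$, and put $\sigma=H_0\ell$. Recall that $\sigma_{H_0}$ attains its maximum only at $p_{\eta_0}$. Choose a smooth nondecreasing function $\beta_0:\mathbb R\to[0,1]$, equal to $1$ at this maximum value, such that $\beta_0(\sigma)\ne0$ implies
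$$
\sigma\ge\tfrac12\max\sigma_{H_0},\qquad H_1\ell\ge2\kappa,\qquad|H_2\ell|\ge2\kappa .
$$
Choose $\vartheta\in C_c^\infty((\varepsilon/4,\infty))$ with $\vartheta\ge0$, with $\vartheta'\le0$ on $[\varepsilon/2,\infty)$, and with $\vartheta'\le-1$ on $[\varepsilon/2,5q]$. Since $H_0\sigma\le0$ by (2.1),
$$
H_0\big(T\vartheta(\ell/T)\beta_0(\sigma)^2\big)\le\vartheta'(\ell/T)\,\sigma\,\beta_0(\sigma)^2 .
$$
By (4.6), the $\mu_j$-integral of the left side is $O(h^{1/2}T)$. Together with (4.8), this gives
$$
\int_{\ell\ge\varepsilon T/2}\beta_0(\sigma)^2\,d\mu_j\le C\int_{\varepsilon T/4\le\ell\le\varepsilon T/2}\beta_0(\sigma)^2\,d\mu_j+o(1).
$$

Fix $L\ge1$. Let $a_j$ be $\beta_0(\sigma)$ times a cutoff in $\ell$ which equals $1$ on $[8L,\varepsilon T/2]$ and is supported in $[4L,\varepsilon T]$. We choose it with $0\le a_j\le1$ and with derivatives bounded uniformly in $j$. Then $a_j$ vanishes except at good points of height at most $\varepsilon T$. The last inequality gives
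$$
\lim\|a_jw_j\|^2\ge c\lim\int_{\ell\ge8L}\beta_0(\sigma)^2\,d\mu_j\ge c\,\mu(\{p_{\eta_0}\}). \tag{4.10}
$$

2\. Integrate the bound of Corollary 3.2 against $\mu_j$. For $|s|,|t|\le T/4$ we have $(sH_1+tH_2)/T\in\frac12\mathcal P$. So (4.7) gives, uniformly in $s,t,t'\in I$,
$$
\int a_j(xe^{sH_1+tH_2})^2\,d\mu_j(x)=\|a_jw_j\|^2+o(1)
$$
and
$$
\int\big(f_x(s,t)-f_x(s,t')\big)^2d\mu_j(x)=\Big\|\Big(U_j\big(\tfrac{t-t'}TH_2\big)-1\Big)f_Lw_j\Big\|^2+o(1).
$$
Hence there are $\tau_j\in[-\frac12,\frac12]$ with
$$
\|a_jw_j\|^2\le C\big\|(U_j(\tau_jH_2)-1)f_Lw_j\big\|^2+o(1).
$$
Since $f_L\in\mathcal A$, we can pass to the limit. By (4.10),
$$
\sup_\tau\big\|(U(\tau H_2)-1)f_L\psi\big\|^2\ge c\,m_\infty,
$$
with $c$ independent of $L$. As $L\to\infty$, Lemma 2.1 and the choice of $\kappa$ show that $f_L\to\mathbf 1_{V_+}$ almost everywhere for $\mu$. Thus $f_L\psi\to\psi_+$ in $\mathcal K$, and the lemma follows. ∎

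### 4.5. Statement of the key estimate

**Proposition 4.5.** *Let $H=(H_j)$ be a sequence in a compact subset of $\mathcal P$ on which the set of fast roots is constant, and let $\alpha$ be a fast root. If $B_+$ is $(H,\alpha)$-thin and $B_-$ is $(-H,-\alpha)$-thin, then*
$$
E(B_-)\,U(2H)\,E(B_+)=0 .
$$

The proof is in §5. We now deduce the theorems.

### 4.6. End of the proofs

*Proof of Theorem 1.* We may assume that $m_\infty>0$, so that $\mu(V_+)>0$. Let $\tau$ be a sequence in $[-\frac12,\frac12]$. By Lemma 2.2 and (2.3), Proposition 4.5 applies to each pair of points of $V_+\times V_-$, both with $H=H_1$ and with $H=H_1+\frac12\tau H_2$. Therefore
$$
\xi=\tfrac12\,U(2H_1)\big(1+U(\tau H_2)\big)\psi_+
$$
is orthogonal to $\psi_-$.

Put $D=\|(U(\tau H_2)-1)\psi_+\|^2$. Since the operators $U$ fix $\psi$,
$$
\langle\xi,\psi\rangle=\mu(V_+),\qquad\|\xi\|^2=\mu(V_+)-\tfrac14D,\qquad\langle\psi_-,\psi\rangle=\|\psi_-\|^2=\mu(V_-).
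$$
Bessel's inequality gives
$$
1\ge\frac{\mu(V_+)^2}{\mu(V_+)-D/4}+\mu(V_-)\ge m_\infty+\tfrac14D .
$$
By Lemma 4.4, $m_\infty\le(1+c_2/4)^{-1}$. Hence $\bar\mu(\mathcal M)\ge c_2/(4+c_2)$. ∎

For Theorem 2, write $G=\mathrm{SL}_2(\mathbb R)\times G'$. Let $\alpha$ be a root of the first factor, and let $H_1$ be the element of its Cartan subspace with $\alpha(H_1)=1$. We use two published results about a finite measure $\nu$ on $X$ which is invariant under $e^{\mathbb RH_1}$.

- If almost every ergodic component has zero entropy, then the leafwise measures along $\exp\mathfrak g_{-\alpha}$ are trivial. Consequently there is a conull Borel set $B$ such that $x,x\exp Y\in B$ with $Y\in\mathfrak g_{-\alpha}$ force $Y=0$. The same holds for $\mathfrak g_\alpha$. See [EL, §§6–7].
- Suppose that $\Gamma\cap G'$ is finite, that almost every ergodic component has positive entropy, and that $\nu$ is $G'$-recurrent. Recurrence means that almost every point of any Borel set returns to it under elements of $G'$ tending to infinity. Then $\nu$ is $\mathrm{SL}_2(\mathbb R)$-invariant [Li, Theorem 1.1].

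*Proof of Theorem 2.* Write $\mu|_X=\nu_0+\nu_1$, where $\nu_0$ collects the ergodic components of $e^{\mathbb RH_1}$ with zero entropy. Both summands are $A$-invariant, since $A$ commutes with this flow.

Poincaré recurrence for $A\cap G'$ shows that $\nu_1$ is $G'$-recurrent. So $\nu_1$ is $\mathrm{SL}_2(\mathbb R)$-invariant. Its lift to $G$ is then left invariant under the dense subgroup $\Gamma\cdot\mathrm{SL}_2(\mathbb R)$, so $\nu_1$ is a multiple of $dx$.

The measure $\nu_0$ is carried by an $(H_1,\alpha)$-thin set $B_+\subset X$ and by a $(-H_1,-\alpha)$-thin set $B_-\subset X$. Define $V_\pm$ using this $H_1$. No $\eta\in\Theta$ is orthogonal to $\alpha$, so by (2.3) and Proposition 4.5,
$$
U(2H_1)E(B_+\cup V_+)\psi\ \perp\ E(B_-\cup V_-)\psi .
$$
Bessel's inequality gives $2\nu_0(X)+m_\infty\le1$. Therefore
$$
\nu_1(X)=1-m_\infty-\nu_0(X)\ge\tfrac12(1-m_\infty).
$$
Lemma 4.3 and Theorem 1 finish the proof. ∎

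## 5. Uncertainty in the fast directions

We now prove Proposition 4.5. The argument has three steps.

- An observable propagated by $e^{TH}$ is frozen, on the scale $h^{1/2}$, in every direction except the fast unstable ones. In the limit it becomes a function of the fast position variables. Propagation by $e^{-TH}$ gives a function of the conjugate momenta.
- To each $x\in X$ we attach a function on $\mathbb R^d$ which describes a packet near $x$.
- Thinness confines one position coordinate, and its conjugate momentum, to short intervals. The elementary uncertainty principle in that coordinate finishes the proof.

### 5.1. Observables at the Ehrenfest time

Choose a basis $Y_1^+,\dots,Y_n^+$ of $\mathfrak u_H$ consisting of root vectors, with $Y_1^+\in\mathfrak g_{-\alpha}$. Let $Y_1^-,\dots,Y_n^-$ be the basis of $\mathfrak u_{-H}$ with $\omega(Y_k^-,Y_l^+)=\delta_{kl}$. Then $Y_1^-\in\mathfrak g_\alpha$. After a linear change of variables and a partial Fourier transform, we have $\mathcal H=L^2(\mathbb R^d)$ and
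$$
\widehat{Y_l^+}=-\partial_{t_l},\qquad\widehat{Y_l^-}=it_l\qquad(1\le l\le n).
$$
Let $\mathcal F_+$ be the identity, and let $\mathcal F_-$ be the unitary Fourier transform in $t_1,\dots,t_n$. For $t\in\mathbb R^d$ put
$$
n_\pm(t)=\exp\sum_{l\le n}t_lY_l^\pm .
$$
Fix a packet $J$ of norm one, and define probability measures on $\bar X$ by
$$
\nu_\pm(B)=\langle U(\pm H)E(B)U(\mp H)J,J\rangle .
$$

**Lemma 5.1.** *For $a\in C(\bar X)$, the operators $\mathcal F_\pm J_j^*\,a(\cdot\,e^{\pm TH_j})\,J_j\mathcal F_\pm^{-1}$ converge weakly to multiplication by*
$$
m_a^\pm(t)=\int a\big(y\,n_\pm(-t)\big)\,d\nu_\pm(y).
$$

*Proof.* The two signs are symmetric, so we treat the sign $+$. Let $\mathcal B_a$ be the weak limit. It satisfies $\|\mathcal B_a\|\le C\sup|a|$.

1\. For $Y\in\mathfrak q$, put $g=e^{h^{1/2}Y}$. Then $R(g)^{-1}a(\cdot\,e^{TH_j})R(g)$ is multiplication by
$$
a\Big(x\,e^{TH_j}\exp\big(-h^{1/2}\mathrm{Ad}(e^{-TH_j})Y\big)\Big).
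$$
Recall that $h^{1/2}=e^{-T}$. If $Y$ is a root vector outside $\mathfrak u_H$, the last factor tends to the identity. By (4.2), $\mathcal B_a$ commutes with $e^{\widehat Y}$. These root vectors span the $\omega$-orthogonal complement of $\mathfrak u_{-H}$. Hence $\mathcal B_a$ is multiplication by a bounded function $m_a$ of $t_1,\dots,t_n$.

If $Y\in\mathfrak u_H$, the last factor is $\exp(-Y)$. This gives
$$
m_a(\cdot+t)=m_{a(\cdot\,n_+(-t))}.
$$
In particular $m_a$ has a uniformly continuous representative. It remains to show that $m_a(0)=\nu_+(a)$, and we may assume that $a\in\mathcal A$.

2\. Let $\varphi_\epsilon$ be a normalized Gaussian of width $\epsilon<1$ in $t_1,\dots,t_n$ and of width one in the other variables. Apply (4.5) with $w=J_j\varphi_\epsilon$.

Consider first a term in which some $Y_l$ is not in $\mathfrak u_{-H}$. Then $(\gamma_1+\dots+\gamma_k)(H_j)\le k-c$ for a fixed $c>0$. By (4.1), this term tends to zero, as does the term $hT\|w\|$.

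If all $Y_l$ lie in $\mathfrak u_{-H}$, then by (4.1) the term is at most
$$
C\|\widehat Y_1\cdots\widehat Y_k\varphi_\epsilon\|+o(1)\le C\epsilon+o(1),
$$
with $C$ independent of $\epsilon$. Thus
$$
|\langle m_a\varphi_\epsilon,\varphi_\epsilon\rangle-\nu_+(a)|\le C\epsilon .
$$
Letting $\epsilon\to0$ completes the proof. ∎

### 5.2. Local functions

Let $\mathcal G$ be the operator on $L^2(\mathbb R^d)$ with kernel
$$
\mathcal G(t',t)=c_\epsilon\exp\Big(-\frac{\epsilon^2|t+t'|^2}4-\frac{|t-t'|^2}{4\epsilon^2}\Big),
$$
normalized to have Hilbert–Schmidt norm one. Its Weyl symbol is a multiple of $e^{-\epsilon^2(|t|^2+|\xi|^2)}$, so it commutes with $\mathcal F_\pm$. Put $\delta=\epsilon^{1/2}$ and $\varrho=\epsilon^{-2}$. Then
$$
\mathfrak p_\epsilon:=\int_{|t|\le\varrho,\ |t-t'|\le\delta}|\mathcal G(t',t)|^2\,dt'\,dt\to1\qquad\text{as }\epsilon\to0 .
$$

The operator $J_j\mathcal G$ is Hilbert–Schmidt. So there are functions $F_{j,x}\in L^2(\mathbb R^d)$ with $(J_j\mathcal G\varphi)(x)=\langle\varphi,F_{j,x}\rangle$. Since $J_j^*J_j$ tends weakly to the identity,
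$$
\int_X\|F_{j,x}\|^2\,dx=\|J_j\mathcal G\|_{HS}^2\to1. \tag{5.1}
$$
Since $\mathcal G$ commutes with $\mathcal F_\pm$, for almost every $(x,t)$ we have
$$
|\mathcal F_\pm F_{j,x}(t)|=\big|\big(J_j\mathcal F_\pm^{-1}\mathcal G(\cdot,t)\big)(x)\big|. \tag{5.2}
$$

### 5.3. Putting things together

Let $C_\pm\subset B_\pm$ be compact, and fix $\epsilon<1$. By thinness and compactness, there are open sets $O_\pm\supset C_\pm$ in $\bar X$ such that
$$
y,\ y\,n_\pm(t)\in O_\pm,\quad|t|\le2\varrho+2\qquad\Longrightarrow\qquad|t_1|\le\delta. \tag{5.3}
$$
Let $N_\pm=\{n_\pm(t):|t|\le\delta\}$. Choose continuous functions $b_\pm:\bar X\to[0,1]$ which equal $1$ on $C_\pm N_\pm$ and vanish outside the open set $O_\pm N_\pm$. Define
$$
S_j^\pm=\int_X\int_{|t|\le\varrho}b_\pm\big(xe^{\pm TH_j}n_\pm(t)\big)\,|\mathcal F_\pm F_{j,x}(t)|^2\,dt\,dx .
$$

*Upper bound.* Fix $x$. By (5.3), the cutoff in the inner integral vanishes unless $t_1$ lies in an interval $I_\pm$ of length $3\delta$, depending on $x$ and $j$. On $L^2(\mathbb R)$, the Hilbert–Schmidt bound gives
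$$
\big\|\mathbf 1_{I_+}(t_1)\,\mathbf 1_{I_-}(-i\partial_{t_1})\big\|\le\big(|I_+||I_-|/2\pi\big)^{1/2}\le3\delta .
$$
The sum of these two projections therefore has norm at most $1+3\delta$, and the same holds on $L^2(\mathbb R^d)$. Apply this to $F_{j,x}$ and integrate in $x$. By (5.1),
$$
\lim\,(S_j^++S_j^-)\le1+3\delta .
$$

*Lower bound.* For fixed $t$, use (5.2) and apply Lemma 5.1 to $a=b_\pm(\cdot\,n_\pm(t))$. The resulting functions of $t$ are equicontinuous, so the limit passes through the $t$-integral. We obtain
$$
\lim S_j^\pm=\int_{|t|\le\varrho}\int_{\mathbb R^d}\int_{\bar X}b_\pm\big(y\,n_\pm(t-t')\big)\,|\mathcal G(t',t)|^2\,d\nu_\pm(y)\,dt'\,dt\ \ge\ \mathfrak p_\epsilon\,\nu_\pm(C_\pm).
$$

Letting $\epsilon\to0$ gives $\nu_+(C_+)+\nu_-(C_-)\le1$. By inner regularity, $\nu_+(B_+)+\nu_-(B_-)\le1$. Packets are dense in $\mathcal K$, so
$$
U(H)E(B_+)U(-H)+U(-H)E(B_-)U(H)\le1 .
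$$
Two orthogonal projections whose sum is at most $1$ have product zero. This gives $E(B_-)U(2H)E(B_+)=0$ and proves Proposition 4.5. ∎
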